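\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sect}{\mathrm{Sect}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dG}{\operatorname{div}_G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Two compactness results for minimal hypersurfaces]
{Two compactness results for minimal hypersurfaces with finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

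\begin{abstract}
We show that a complete, two-sided, immersed minimal hypersurface $M^n$ with finite index is compact in two situations. In the first, $n\le6$ and the ambient manifold has non-negative sectional curvature and uniformly positive Ricci or bi-Ricci curvature. This extends a theorem of Catino, Mastrolia and Roncoroni to the first dimension they left open. In the second, $n\le10$ and the ambient sectional curvature is positive and sufficiently pinched. In particular, $\Sp^{n+1}$ contains no complete, two-sided, stable minimal hypersurface for $n\le10$, a fact previously known for $n\le6$. The proofs use divergence identities weighted by a harmonic function. In the first, an obstacle problem takes the place of Simons' identity.
\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 53C42, 53C21}

\section{Introduction}

A minimal hypersurface is \emph{stable} if the second variation of its area is non-negative for every compactly supported deformation. A closed two-sided hypersurface in a manifold of positive Ricci curvature is never stable, as one sees by moving it with unit normal speed \cite{Sim}. For a complete non-compact hypersurface this deformation has to be cut off, and there is no a priori control on the volume growth with which to estimate the error.

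The same difficulty is central to the stable Bernstein problem, which asks whether a complete, two-sided, stable minimal hypersurface $M^n\to\RR^{n+1}$ is flat. The answer is positive for $n=2$ \cite{dCP,FCS,Pog}. For $n=3$ it was given by Chodosh and Li \cite{CL}, and then by Catino, Mastrolia and Roncoroni \cite{CMR} with a different method. The case $n=4$ is due to Chodosh, Li, Minter and Stryker \cite{CLMS}, the case $n=5$ to Mazet \cite{Maz}, and the case $n=6$ to Hong, Li and Wang \cite{HLW}. There are counterexamples for $n\ge7$ \cite{BDGG,HS}, so the range of dimensions is now settled.

Less is known in positive curvature. After work of Shen and Ye \cite{ShYe} and of Elbert, Nelli and Rosenberg \cite{ENR} (see also \cite{CLS} for $n=3$), it was shown in \cite[Theorem 1.2]{CMR} that finite index forces compactness when $n\le5$ and the ambient manifold has non-negative sectional curvature and uniformly positive Ricci or bi-Ricci curvature. The authors of \cite{CMR} asked about higher dimensions. Recently Z.~Wang \cite{Wang} reached $n=6$ for the round sphere, allowing any constant mean curvature. His proof uses the Simons identity of a space form and the curvature bound that follows from \cite{HLW}. To our knowledge, the case $n=6$ was open for general ambient manifolds, and the cases $n\ge7$ were open even for the sphere.

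In this paper $M^n\to(N^{n+1},h)$, $n\geq 2$, is a smooth, connected, two-sided minimal immersion without boundary, with induced metric $g$, unit normal $\nu$ and second fundamental form $A$. We set
\[
\rho:=\Ric_h(\nu,\nu),\qquad V:=|A|^2+\rho .
\]
Stability means that
\begin{equation}\label{eq-st}
\int_M V\varphi^2\le\int_M|\nabla\varphi|^2\qquad\forall\varphi\in C_0^\infty(M).
\end{equation}
The \emph{index} is the supremum of the dimensions of the subspaces of $C_0^\infty(M)$ on which $\int_M(|\nabla\varphi|^2-V\varphi^2)$ is negative definite. The \emph{bi-Ricci curvature} \cite{ShYe} of an orthonormal pair $e,e'$ is $\Ric_h(e,e)+\Ric_h(e',e')-\Sect_h(e,e')$.

Our first result answers the question of \cite{CMR} for $n=6$, with no additional hypothesis.

\begin{theorem}\label{t1}
Let $n\le6$. Suppose that $(N^{n+1},h)$ has non-negative sectional curvature, and that its Ricci curvature or its bi-Ricci curvature is bounded below by a positive constant. Then every complete, two-sided, immersed minimal hypersurface $M^n\to(N^{n+1},h)$ with finite index is compact.
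\end{theorem}

The second result goes four dimensions past the range of the stable Bernstein theorem.

\begin{theorem}\label{t2}
There is a universal constant $\eps>0$ with the following property. If $n\le10$ and $1\le\Sect_h\le1+\eps$, then every complete, two-sided, immersed minimal hypersurface $M^n\to(N^{n+1},h)$ with finite index is compact.
\end{theorem}

\begin{corollary}\label{cor}
There is no complete, two-sided, immersed, stable minimal hypersurface in $(N^{n+1},h)$ in either of the following cases:
\begin{itemize}
\item[(i)] $n\le6$, $\Sect_h\ge0$ and $\Ric_h$ is uniformly positive, for instance if $N$ is closed with positive sectional curvature;
\item[(ii)] $n\le10$ and $1\le\Sect_h\le1+\eps$, for instance if $N$ is the round sphere $\Sp^{n+1}$.
\end{itemize}
\end{corollary}

We assume neither properness nor bounds on $|A|$ or on the volume growth, and we use no Bernstein theorem. We do not claim that the bounds on the dimension are sharp. The question of \cite{CMR} remains open for $n\ge7$ in general, and for $n\ge11$ in the sphere.

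The conformal method of \cite{CMR} rests on \eqref{eq-st} and on an inequality $\Ric_g\ge(c-\frac{n-1}nV)g$ with $c>0$. For $n=6$ these two facts do not imply compactness, since they hold on the hyperbolic space $\mathbb H^6$ with $V=25/4$. We therefore bring in the Codazzi equation. In space forms this was done in \cite{HLW,Wang}, by combining stability with the Bochner, Codazzi and Simons identities, weighted by a Green function (see also \cite{CL,CCMMR}). The identities in our proof of Theorem \ref{t2} are those of \cite[Section 3]{HLW}, including the estimate of Schoen, Simon and Yau \cite{SSY}. What we add there is a combination that stays positive up to $n=10$, and a cut-off argument that needs no curvature bound.

Theorem \ref{t1} requires a further idea. In a general ambient manifold, the error terms in Simons' identity are not controlled by lower curvature bounds. We use only two components of the Codazzi equation, which are controlled when $\Sect_h\ge0$, and we test them against the solution of a double obstacle problem. No other derivative of $A$ appears. Stability is then applied to two test functions jointly, a device used in a different form in \cite{HLW}.

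\section{Proof of Theorem \ref{t1}}

The cases $n\le5$ are contained in \cite{CMR}, so we only need to treat $n=6$. The first subsection holds for every $n$ and will be used again in Section \ref{s3}. Throughout, $\Sect_h\ge0$, $M$ is complete with finite index, and we assume by contradiction that $M$ is non-compact.

\subsection{Harmonic weights}\label{ss-harm}
By \cite[Proposition 1]{FC}, $M$ is stable outside a compact set, and there it carries a smooth function $u>0$ with
\[
\Delta u=-Vu .
\]
Let $K$ be a smooth compact domain containing that set in its interior, and let $\Omega$ be an unbounded component of $M\setminus K$. The following construction of a harmonic function on $\Omega$ is classical; see \cite{LT}.

\begin{lemma}\label{l-G}
There exist a positive harmonic function $G\in C^\infty(\overline\Omega)$, an interval $I$ equal to $(0,1)$ or to $(1,2)$, and constants $c_0,C>0$ such that, for all $p\in I$,
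\begin{equation}\label{eq-G}
\int_\Omega G^p|\nabla\log G|^2=\frac{c_0}{|p-1|},\qquad
\int_\Omega G^pV\le\frac C{|p-1|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $M_j\supset K$ be an exhaustion of $M$ by smooth bounded open sets. Let $f_j$ be harmonic in $\Omega\cap M_j$, equal to $0$ on $\partial\Omega$ and to a constant $T_j>0$ on $\Omega\setminus M_j$. We choose $T_j$ so that the flux of $\nabla f_j$ through $\partial\Omega$ into $\Omega$ is one. By the coarea formula,
\begin{equation}\label{eq-coarea}
\int_\Omega\psi(f_j)|\nabla f_j|^2=\int_0^{T_j}\psi(t)\,dt
\qquad\text{for every Borel function }\psi\ge0.
\end{equation}
In particular $\phi_j:=1-f_j/T_j$ has Dirichlet energy $1/T_j$. By the Dirichlet principle, $T_j$ increases to some $T\in(0,\infty]$. The Harnack inequality and the Hopf lemma, together with the normalization of the flux, show that the $f_j$ are locally uniformly bounded. Hence a subsequence converges, locally smoothly on $\overline\Omega$, to a harmonic function $f$ which vanishes on $\partial\Omega$, has flux one, and satisfies $0\le f<T$.

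We claim that \eqref{eq-coarea} holds for $f$ and $T$. By Fatou's lemma, the image under $f$ of the measure $|\nabla f|^2dV_g$ is at most the Lebesgue measure of $(0,T)$. If $T<\infty$, testing $\Delta f=0$ with $\phi_j$ gives $1\le T_j^{-1/2}\|\nabla f\|_{L^2}$, so the total mass is $T$. If $T=\infty$, testing with $\phi_j(t-f)_+$ gives
\[
\int_{\{f<t\}}\phi_j|\nabla f|^2=t+\int_\Omega(t-f)_+\ip{\nabla f}{\nabla\phi_j}\ge t-t^{3/2}T_j^{-1/2},
\]
so $(0,t)$ has mass $t$ for every $t>0$. The claim follows in both cases. Now put
\begin{align*}
G&:=1-f/T,& I&:=(1,2),&\varphi_j&:=\phi_j^{p/2}&&\text{if }T<\infty,\\
G&:=1+f,& I&:=(0,1),&\varphi_j&:=(1+f_j)^{p/2}\phi_j&&\text{if }T=\infty.
\end{align*}
The claim gives the first formula in \eqref{eq-G}, with $c_0=1/T$ and $c_0=1$ respectively. Moreover $\varphi_j\to G^{p/2}$ locally uniformly. By \eqref{eq-coarea}, the energy of $\varphi_j$ is at most
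\[
\frac{p^2}{4T_j(p-1)},\qquad\text{respectively}\qquad\frac{p^2}{2(1-p)}+\frac{2(1+T_j)^p}{T_j}.
\]
Fix a smooth $\eta$ that vanishes near $\partial\Omega$ and equals $1$ outside a compact subset of $\overline\Omega$. The stability inequality for $\eta\varphi_j$ and Fatou's lemma give the second formula.
\end{proof}

From now on we write
\[
X:=\nabla\log G,\qquad x:=|X|,\qquad q:=x^2,\qquad B:=\nabla^2\log G,\qquad z:=\nabla\log u-\tfrac12X .
\]
We let $v:=X/x$ where $X\ne0$, and let $v$ be any measurable unit field elsewhere. We identify symmetric tensors with endomorphisms, and set
\[
b:=Bv,\qquad\zeta:=xz,\qquad\xi:=\zeta-b .
\]
Thus $\tr B=-q$ and $\nabla q=2xb$. For a vector field $Z$, let
\[
\dG Z:=G^{-1}\dv(GZ)=\dv Z+\ip XZ .
\]
The equations for $G$ and $u$, together with Bochner's formula, give
\begin{equation}\label{eq-basic}
\begin{aligned}
\dG X&=0,&\dG z&=\tfrac14q-V-|z|^2,\\
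\dG(qX)&=2B(X,X),\quad&\dG(BX)&=|B|^2-B(X,X)+\Ric_g(X,X).
\end{aligned}
\end{equation}
Consequently
\begin{equation}\label{eq-qz}
\dG(qz)=\tfrac14q^2-Vq+|b|^2-|\xi|^2 .
\end{equation}
By the Gauss equation,
\begin{equation}\label{eq-gauss}
\Ric_g(W,W)=Q(W)-|AW|^2,\qquad Q(W):=\sum_{i=1}^nR^h(W,e_i,W,e_i)\ge0,
\end{equation}
where $\{e_i\}$ is an orthonormal frame of $M$. We shall often use that a trace-free symmetric tensor $S$ in dimension $k$ satisfies $|SW|^2\le\frac{k-1}k|S|^2|W|^2$.

Let $U\Subset\Omega$ be a smooth open set and let $C_0>0$. Consider a continuous function $\Phi\ge q$ on $\overline U$, a function $\cD\in L^1(U)$, and an integrable vector field $Z$ whose distributional divergence is integrable. We call $(Z,\Phi,\cD)$ a \emph{$C_0$-triple} on $U$ if
\begin{gather}
(1+q)\Phi\le\cD\le C_0\dG Z\quad\text{and}\quad|Z|^2\le C_0\Phi\cD\qquad\text{a.e. in }U,\label{eq-tr1}\\
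\int_UG^p\Phi\le\frac{C_0}{|p-1|}\qquad\forall p\in I.\label{eq-tr2}
\end{gather}
In both theorems, the contradiction will come from the next lemma.

\begin{lemma}\label{l-cut}
There is no $C_0$ such that every smooth $U\Subset\Omega$ carries a $C_0$-triple.
\end{lemma}

\begin{proof}
Suppose there is one, and let $C$ denote constants depending only on $C_0$. For a Lipschitz function $\chi$ with compact support in $U$ we have $\int G\chi^2\dG Z=-2\int G\chi\ip Z{\nabla\chi}$. By \eqref{eq-tr1} and the Cauchy--Schwarz inequality,
\[
\int_UG(1+q)\Phi\chi^2\le\int_UG\cD\chi^2\le C\int_UG\Phi|\nabla\chi|^2 .
\]
Replace $\chi$ by $G^{(p-1)/2}\chi$. The new term $C(p-1)^2\int G^pq\Phi\chi^2$ on the right is absorbed when $|p-1|$ is small in terms of $C_0$. For such $p\in I$, \eqref{eq-tr2} gives
\[
\int_UG^pq\chi^2\le\frac{C\sup|\nabla\chi|^2}{|p-1|}.
\]
Let $d$ be the distance from $\partial\Omega$, and let $R>2L>0$. As $M$ is complete, there is a function $\chi$ with compact support in $\Omega$ such that $|\nabla\chi|\le1/L$ and $\chi=1$ on $\{2L\le d\le R\}$. We choose $U$ containing its support, and then let $R\to\infty$. By \eqref{eq-G},
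\[
c_0-|p-1|\int_{\Omega\cap\{d<2L\}}G^pq\le\frac C{L^2}.
\]
Letting $p\to1$ and then $L\to\infty$ gives $c_0\le0$, which is false.
\end{proof}

\subsection{An obstacle problem}
For the rest of this section $n=6$. For a unit vector $e$ tangent to $M$, the bi-Ricci curvature of the pair $e,\nu$ equals $Q(e)+\rho$. After scaling $h$, either hypothesis of Theorem \ref{t1} therefore gives
\begin{equation}\label{eq-pos}
Q(W)+\rho|W|^2\ge|W|^2\qquad\forall W\in TM.
\end{equation}
Fix a smooth $U\Subset\Omega$, and consider the locally Lipschitz function $\mu:=xA(v,v)$.

\begin{lemma}\label{l-obs}
There is $w\in C^1(\overline U)$, belonging to $W^{2,s}(U)$ for all $s<\infty$, such that $w=0$ on $\partial U$, $|w|\le\frac18$ and, with $\Gamma:=\{|w|=\frac18\}$,
\begin{align}
&\Delta w=\tfrac3{10}\mu+\tfrac{12}5qw&&\text{a.e. in }U\setminus\Gamma,\label{eq-off}\\
&\nabla w=0,\quad\nabla^2w=0,\quad-w\mu\ge8qw^2&&\text{a.e. in }\Gamma.\label{eq-on}
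\end{align}
\end{lemma}

\begin{proof}
We use the standard penalization method \cite{KS}. Let $\beta(t):=\operatorname{sgn}(t)(|t|-\frac18)_+$. Minimizing a convex functional, we find classical solutions of
\[
\Delta w_k=\tfrac3{10}\mu+\tfrac{12}5qw_k+k\beta(w_k)\quad\text{in }U,\qquad w_k=0\quad\text{on }\partial U.
\]
Evaluating the equation at the extrema of $w_k$ gives $k|\beta(w_k)|\le\sup_U|\mu|$. Hence $w_k$ and $\Delta w_k$ are uniformly bounded. Along a subsequence, $w_k\to w$ in $C^1(\overline U)$ and weakly in every $W^{2,s}$, and $k\beta(w_k)\to\gamma$ weakly$^*$ in $L^\infty$. We have $|w|\le\frac18$ and $w\gamma\ge0$, and $\gamma=0$ outside $\Gamma$. This proves \eqref{eq-off}. The points of $\Gamma$ are interior extrema, so $\nabla w=0$ on $\Gamma$, and hence $\nabla^2w=0$ a.e. on $\Gamma$. There $w(\frac3{10}\mu+\frac{12}5qw)=-w\gamma\le0$, which proves \eqref{eq-on}.
\end{proof}

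\subsection{Weighted divergence identities}
For a vector $W$ we write $W=W_1v+W'$ with $W'\perp v$. For a symmetric tensor $S$, we denote by $S^\circ$ the trace-free part of its restriction to $v^\perp$. Put
\[
a:=Av,\qquad E:=B+\tfrac15(qg-X\otimes X).
\]
Then $\mu=xa_1$, $\tr E=0$ and $Ev=b$. On $v^\perp$ the tensors $A$ and $E$ restrict to $A^\circ-\frac15a_1g$ and $E^\circ-\frac15b_1g$, so that
\begin{equation}\label{eq-split}
\begin{gathered}
|A|^2=\tfrac65a_1^2+2|a'|^2+|A^\circ|^2,\qquad|E|^2=\tfrac65b_1^2+2|b'|^2+|E^\circ|^2,\\
\ip AE=\tfrac65a_1b_1+2\ip{a'}{b'}+\ip{A^\circ}{E^\circ}.
\end{gathered}
\end{equation}
With $w$ as in Lemma \ref{l-obs}, we set
\[
Y:=\nabla w,\qquad H:=\nabla^2w,\qquad F:=\Delta w,\qquad m:=qw,\qquad\theta:=\tfrac45+\tfrac{18}5w^2,
\]
and we introduce the trace-free tensors
\[
\Sigma:=\tfrac12(z\otimes Y+Y\otimes z)-\tfrac16\ip zYg,\qquad P:=H-\tfrac16Fg-\tfrac65\Sigma .
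\]
The vector fields we need are
\begin{align*}
Z_1&:=BX+\tfrac3{10}qX-\theta qz,\\
Z_2&:=HY-FY-\tfrac12|Y|^2X-\tfrac65|Y|^2z+\tfrac{12}5mY,\\
Z_3&:=\tfrac12\big(\mu Y-A(Y,v)X\big)+\big(\tfrac14Y_1-\tfrac12wx\big)AX .
\end{align*}
The first two express Bochner's formula and stability, for $X$ and for $Y$. The third expresses the Codazzi equation. All pointwise statements below hold almost everywhere.

\begin{lemma}\label{l-Z12}
Let $\cN:=\frac13b_1^2+|b'|^2+|E^\circ|^2+\frac45|\xi|^2$. Then
\begin{align*}
\dG Z_1\ge{}&\cN-\tfrac1{25}\mu^2+\tfrac35q|a'|^2+\tfrac45q|A^\circ|^2+\tfrac{18}5w^2q|A|^2-\tfrac9{10}m^2\\
&-\tfrac{36}5wx\ip\zeta Y+Q(X)+\tfrac45\rho q,\\
\dG Z_2\ge{}&|P|^2-\tfrac56F^2+\tfrac{12}5mF+\big(\tfrac{12}5m-F\big)\ip XY-\tfrac25F\ip zY\\
&+\tfrac{21}{10}q|Y|^2+\tfrac{11}{30}|A|^2|Y|^2+\tfrac{24}5wx\ip bY+Q(Y)+\tfrac65\rho|Y|^2 .
\end{align*}
\end{lemma}

\begin{proof}
We have $|B|^2=|E|^2+\frac25B(X,X)+\frac15q^2$. Hence \eqref{eq-basic} and \eqref{eq-qz} give
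\[
\dG Z_1=|E|^2-\theta|b|^2+\theta|\xi|^2+\theta Vq+\Ric_g(X,X)-\tfrac9{10}m^2-\tfrac{36}5wx\ip\zeta Y .
\]
Since $\frac45\le\theta<\frac{13}{15}$, the first three terms add up to at least $\cN$. The first inequality now follows from \eqref{eq-gauss} and \eqref{eq-split}.

The identity $\dv(HY-FY)=|H|^2-F^2+\Ric_g(Y,Y)$ holds in the sense of distributions, by approximation of $w$ in $W^{2,2}$. Also $\dG(\frac12|Y|^2X)=H(X,Y)$. Therefore
\begin{align*}
\dG Z_2={}&|H|^2-F^2-F\ip XY+\Ric_g(Y,Y)+\tfrac65|Y|^2\big(V+|z|^2-\tfrac14q\big)-\tfrac{12}5H(z,Y)\\
&+\tfrac{12}5\big(q|Y|^2+mF+m\ip XY+2wx\ip bY\big).
\end{align*}
As $|\Sigma|^2=\frac12|z|^2|Y|^2+\frac13\ip zY^2\le\frac56|z|^2|Y|^2$, we have
\[
|H|^2-\tfrac{12}5H(z,Y)+\tfrac65|z|^2|Y|^2\ge|P|^2+\tfrac16F^2-\tfrac25F\ip zY .
\]
Finally, $\Ric_g(Y,Y)\ge Q(Y)-\frac56|A|^2|Y|^2$.
\end{proof}

\begin{lemma}\label{l-Z3}
We have
\[
\dG Z_3=\tfrac{11}{24}\mu F-\tfrac14xP(a,v)+\tfrac3{10}\mu\ip XY-\tfrac34q\ip{a'}Y-\tfrac35m\mu+\mathcal R+T_2+\mathcal K,
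\]
where
\begin{align*}
\mathcal R:={}&\tfrac12\big(2E(a,Y)-a_1\ip bY-A(Y,b')\big)+\tfrac14\big(E(a,Y')+Y_1\ip AE\big)\\
&-\tfrac3{20}\big(\ip a\zeta Y_1+\ip aY\zeta_1\big)+\tfrac1{20}a_1\ip\zeta Y,\\
T_2:={}&-\tfrac12wx\big(\ip ab+\ip AE\big),
\end{align*}
and $|\mathcal K|\le\frac12Q(X)+\rho\big(\frac9{16}|Y|^2+\frac1{256}q\big)$.
\end{lemma}

\begin{proof}
The field $Z_3$ is linear in $(Y,w)$ with Lipschitz coefficients, so it belongs to $W^{1,2}$. It vanishes on $\{X=0\}$. Almost everywhere on that set $\dG Z_3=0$ and $B=0$, so the formula holds there with $\mathcal K=0$.

Where $X\ne0$ we have $\nabla x=b$, $\nabla_Wv=(BW)'/x$ and $BW=EW-\frac15qW'$. Put
\[
\kappa_1:=(\nabla_YA)(v,v)-(\nabla_vA)(Y,v),\qquad\kappa_2:=(\dv A)(v).
\]
From
\begin{align*}
Y(\mu)&=x(\nabla_YA)(v,v)+2B(a,Y)-a_1\ip bY,\\
X\big(A(Y,v)\big)&=x(\nabla_vA)(Y,v)+xH(a,v)+A(Y,b'),\\
\dG(AX)&=x\kappa_2+\ip AE+\tfrac65x\mu,
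\end{align*}
we obtain
\begin{align*}
\dG\big(\mu Y-A(Y,v)X\big)={}&x\kappa_1+\mu F-xH(a,v)+\mu\ip XY-\tfrac25q\ip{a'}Y\\
&+2E(a,Y)-a_1\ip bY-A(Y,b'),\\
\dG(Y_1AX)={}&Y_1x\kappa_2+xH(a,v)+\tfrac65\mu\ip XY-\tfrac15q\ip{a'}Y\\
&+E(a,Y')+Y_1\ip AE,\\
\dG(wxAX)={}&m\kappa_2+\mu\ip XY+q\ip{a'}Y+\tfrac65m\mu+wx\big(\ip ab+\ip AE\big).
\end{align*}
We add these identities with coefficients $\frac12,\frac14,-\frac12$, and substitute
\[
xH(a,v)=xP(a,v)+\tfrac16\mu F+\tfrac35\big(\ip a\zeta Y_1+\ip aY\zeta_1\big)-\tfrac15a_1\ip\zeta Y .
\]
This gives the formula, with $\mathcal K=\frac12x\kappa_1+(\frac14Y_1-\frac12wx)x\kappa_2$.

By the Codazzi equation and minimality,
\[
|\kappa_1|=|R^h(Y,v,\nu,v)|,\qquad|\kappa_2|=\Big|\sum_iR^h(v,e_i,\nu,e_i)\Big|.
\]
Since $\Sect_h\ge0$, the symmetric forms $R^h(\cdot,v,\cdot,v)$ and $\sum_iR^h(\cdot,e_i,\cdot,e_i)$ are positive semidefinite. The Cauchy--Schwarz inequality for these forms gives $\kappa_1^2\le|Y|^2Q(v)\rho$ and $\kappa_2^2\le Q(v)\rho$. Hence $|\mathcal K|\le\sqrt{Q(X)\rho}\,(\frac34|Y|+\frac1{16}x)$, and Young's inequality gives the stated bound.
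\end{proof}

\subsection{The pointwise estimate}
Set
\[
\Phi:=q+|Y|^2,\qquad\cD_0:=|E|^2+|\xi|^2+|P|^2+m^2+(1+V)\Phi .
\]

\begin{lemma}\label{l-main}
There is a universal constant $c>0$ such that $\dG(Z_1+Z_2+Z_3)\ge c\,\cD_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: summing the three formulas.} By Lemma \ref{l-obs}, the equality $FY=(\frac3{10}\mu+\frac{12}5m)Y$ holds both on and off $\Gamma$. So the terms containing $\ip XY$ in Lemmas \ref{l-Z12} and \ref{l-Z3} cancel, and
\[
-\tfrac25F\ip zY=-\tfrac3{25}a_1\ip\zeta Y-\tfrac{24}{25}wx\ip\zeta Y .
\]
We include these two terms in
\begin{align*}
T_1&:=\mathcal R-\tfrac3{25}a_1\ip\zeta Y,\\
T_3&:=wx\big\langle\tfrac{24}5b-\big(\tfrac{36}5+\tfrac{24}{25}\big)\zeta,Y\big\rangle=-wx\ip{3.36\,b+8.16\,\xi}Y .
\end{align*}
By \eqref{eq-pos}, the terms containing $Q$, $\rho$ and $\mathcal K$ add up to at least
\[
\tfrac12\big(Q(X)+Q(Y)+\rho\Phi\big)\ge\tfrac14(1+\rho)\Phi .
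\]
Since $P$ is trace-free, $P(a,v)^2\le|P|^2(\frac56a_1^2+\frac12|a'|^2)$. By Young's inequality,
\[
\tfrac14x|P(a,v)|\le\tfrac56|P|^2+\tfrac1{64}\mu^2+\tfrac3{320}q|a'|^2,\qquad
\tfrac34q|\ip{a'}Y|\le\tfrac{15}{32}q|a'|^2+\tfrac3{10}q|Y|^2 .
\]
The first of these is needed only off $\Gamma$, because $P=0$ on $\Gamma$. We arrive at
\begin{equation}\label{eq-sum}
\begin{aligned}
\dG(Z_1+Z_2+Z_3)\ge{}&\mathcal S+\tfrac1{10}q\big(|a'|^2+|A^\circ|^2\big)+\tfrac16|P|^2+\tfrac14(1+\rho)\Phi+\cN\\
&+\tfrac{11}{30}|A|^2|Y|^2+\tfrac{18}5w^2q|A|^2+\tfrac95q|Y|^2+T_1+T_2+T_3,
\end{aligned}
\end{equation}
where
\[
\mathcal S:=-\tfrac56F^2+\tfrac{11}{24}\mu F+\tfrac{12}5mF-\tfrac35m\mu-\tfrac9{10}m^2-\tfrac1{25}\mu^2-\tfrac1{64}\mu^2\mathbf 1_{U\setminus\Gamma}.
\]

\emph{Step 2: the terms $T_1,T_2,T_3$.} All decimals in this step are exact. We use $\zeta=b+\xi$, \eqref{eq-split} and
\begin{gather*}
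E(a,v)=\ip ab,\qquad E(a,Y')=\ip{a_1b'+E^\circ a'-\tfrac15b_1a'}{Y'},\\
A(Y,b')=Y_1\ip{a'}{b'}+\ip{A^\circ b'-\tfrac15a_1b'}{Y'}.
\end{gather*}
These give $T_1=\ip JY$, where
\begin{align*}
J_1&=a_1(0.43\,b_1-0.37\,\xi_1)+\ip{a'}{0.85\,b'-0.15\,\xi'}+\tfrac14\ip{A^\circ}{E^\circ},\\
J'&=a_1(0.78\,b'-0.07\,\xi')+\tfrac54E^\circ a'-(0.4\,b_1+0.15\,\xi_1)a'-\tfrac12A^\circ b'.
\end{align*}
Since $|E^\circ a'|^2\le\frac45|E^\circ|^2|a'|^2$, the sum of the two middle terms of $J'$ has squared norm at most $2|a'|^2\big(\frac54|E^\circ|^2+(0.4\,b_1+0.15\,\xi_1)^2\big)$. We apply the Cauchy--Schwarz inequality to $J_1$ and to $J'$, with the weights in \eqref{eq-split}. This gives $|J|^2\le|A|^2\cM_1$, where
\begin{align*}
\cM_1:={}&\tfrac56(0.43\,b_1-0.37\,\xi_1)^2+\tfrac12|0.85\,b'-0.15\,\xi'|^2+\tfrac1{16}|E^\circ|^2\\
&+\tfrac56|0.78\,b'-0.07\,\xi'|^2+\tfrac54|E^\circ|^2+(0.4\,b_1+0.15\,\xi_1)^2+\tfrac14|b'|^2 .
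\end{align*}
In the same way, $T_2=-\frac12wx\big(\frac{11}5a_1b_1+3\ip{a'}{b'}+\ip{A^\circ}{E^\circ}\big)$ satisfies
\begin{equation}\label{eq-T2}
T_2^2\le w^2q|A|^2\cM_2,\qquad\cM_2:=\tfrac{121}{120}b_1^2+\tfrac98|b'|^2+\tfrac14|E^\circ|^2 .
\end{equation}
Finally, $|w|\le\frac18$ gives $T_3^2\le q|Y|^2\cM_3$, with $\cM_3:=|0.42\,b+1.02\,\xi|^2$.

\emph{Step 3: the estimate on $U\setminus\Gamma$.} Substituting $F=\frac3{10}\mu+\frac{12}5m$, we find
\[
\mathcal S=\tfrac{11}{1600}\mu^2+\tfrac1{50}\mu m+\tfrac3{50}m^2\ge\tfrac3{625}\mu^2+\tfrac1{100}m^2,
\]
where we used $\frac1{50}|\mu m|\le\frac1{500}\mu^2+\frac1{20}m^2$. By \eqref{eq-split}, the first two terms on the right of \eqref{eq-sum} thus add up to at least $\frac1{250}q|A|^2+\frac1{100}m^2$. By Step 2 and Young's inequality,
\[
|T_1|+|T_2|+|T_3|\le\tfrac5{14}|A|^2|Y|^2+\tfrac{18}5w^2q|A|^2+\tfrac32q|Y|^2+\cM,
\]
with $\cM:=\frac7{10}\cM_1+\frac5{72}\cM_2+\frac16\cM_3$. The table lists the coefficients of these three forms, each with an error smaller than $10^{-4}$.
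\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccccc}
&b_1^2&b_1\xi_1&\xi_1^2&|b'|^2&\ip{b'}{\xi'}&|\xi'|^2&|E^\circ|^2\\\hline
\frac7{10}\cM_1&0.2199&-0.1016&0.0956&0.7828&-0.1530&0.0107&0.9188\\
\frac5{72}\cM_2&0.0700&0&0&0.0781&0&0&0.0174\\
\frac16\cM_3&0.0294&0.1428&0.1734&0.0294&0.1428&0.1734&0
\end{array}
\]
Summing the columns and using $0.05|b||\xi|\le0.005|b|^2+0.125|\xi|^2$, we get
\[
\cM\le0.32\,b_1^2+0.9|b'|^2+0.94|E^\circ|^2+0.27|\xi|^2+0.05|b||\xi|\le0.98\,\cN .
\]
Since $\frac{11}{30}-\frac5{14}=\frac1{105}$, the right-hand side of \eqref{eq-sum} is at least
\begin{equation}\label{eq-low}
\tfrac1{50}\cN+\tfrac16|P|^2+\tfrac1{100}m^2+\tfrac1{250}|A|^2\Phi+\tfrac14(1+\rho)\Phi .
\end{equation}

\emph{Step 4: the estimate on $\Gamma$.} Here $Y$, $F$, $T_1$ and $T_3$ vanish, and $w^2=\frac1{64}$. By \eqref{eq-on} we have $-m\mu\ge8m^2$. Together with $\mu^2\le\frac56q|A|^2$, this gives
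\[
\mathcal S\ge\tfrac{39}{10}m^2-\tfrac1{30}q|A|^2 .
\]
By \eqref{eq-T2}, $|T_2|\le w^2q|A|^2+\frac14\cM_2\le w^2q|A|^2+\frac45\cN$. The remaining coefficient of $q|A|^2$ in \eqref{eq-sum} is $\frac{13}5\cdot\frac1{64}-\frac1{30}>\frac1{250}$. Hence \eqref{eq-low} is a lower bound on $\Gamma$ as well, and the lemma follows.
\end{proof}

\subsection{Final estimate}
In this subsection $C$ denotes universal constants. From \eqref{eq-basic} and \eqref{eq-qz},
\[
\dG(\Phi z)=\tfrac14q\Phi-V\Phi+|b|^2-|\xi|^2-|z|^2|Y|^2+2H(z,Y).
\]
Moreover,
\[
2H(z,Y)=2P(z,Y)+\tfrac13F\ip zY+\tfrac{12}5|\Sigma|^2\ge\tfrac65|z|^2|Y|^2-\big(2|P|+|F|\big)|z||Y|,
\]
and $F^2\le C\cD_0$ by Lemma \ref{l-obs}. Therefore
\[
\dG(\Phi z)\ge\tfrac14q\Phi+\tfrac1{10}|z|^2|Y|^2-C\cD_0 .
\]
For a small universal $\delta>0$, set
\[
Z:=Z_1+Z_2+Z_3+\delta\Phi z,\qquad\cD:=|B|^2+|H|^2+\big(1+q+|A|^2+|z|^2\big)\Phi .
\]
The definitions of $E$, $P$ and $\xi$ show that $\cD\le C(\cD_0+q\Phi+|z|^2|Y|^2)$. So Lemma \ref{l-main} gives $\cD\le C\dG Z$. Since $|w|\le\frac18$, each term of $Z$ is bounded by $C\sqrt{\Phi\cD}$. This proves \eqref{eq-tr1}.

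To check \eqref{eq-tr2}, recall that $w=0$ on $\partial U$ and $|F|\le x|A|+q$. For $p\in I$, an integration by parts gives
\[
\int_UG^p|Y|^2=-\int_UG^pw\big(F+p\ip XY\big)\le\frac12\int_UG^p|Y|^2+C\int_UG^p(q+V).
\]
By Lemma \ref{l-G}, \eqref{eq-tr2} holds with a constant independent of $U$. Thus every smooth $U\Subset\Omega$ carries a $C_0$-triple, with the same $C_0$. This contradicts Lemma \ref{l-cut}, and Theorem \ref{t1} is proved. \qed

\section{Proof of Theorem \ref{t2}}\label{s3}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $n\le10$ and $1\le\Sect_h\le1+\eps$, with $\eps\le1$ to be chosen. Suppose that $M$ is non-compact. We keep the notation of Subsection \ref{ss-harm}, and all constants below are universal. We have $\rho\ge n$. The curvature tensor of $h$ differs from that of constant curvature one by $O(\eps)$. By the Codazzi equation, $\nabla A$ therefore differs by $O(\eps)$ from a totally symmetric trace-free tensor $T$. Set
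\[
\Phi:=1+q+|A|^2,\qquad\cD:=|B|^2+|\nabla A|^2+\Phi\big(\Phi+|z|^2\big).
\]
The error terms below are bounded by $C\eps(1+|\nabla A|+x|A|+|z||A|)$, hence by $C\eps\cD$.

\emph{Step 1: the Bochner and Codazzi identities.} The tensor $D:=B+X\otimes X=\nabla^2G/G$ is trace-free. Since $\dv(A^2)=\frac12\nabla|A|^2+O(\eps|A|)$, we have
\[
\dG\big(A^2X-\tfrac12|A|^2X\big)=\ip{A^2}D+O(\eps x|A|).
\]
Consider
\[
Z_4:=BX+\tfrac3{10}qX-\tfrac25qz+\tfrac45\big(A^2X-\tfrac12|A|^2X\big).
\]
We have $B(X,X)=D(X,X)-q^2$ and
\[
|B|^2=|D|^2-2D(X,X)+q^2,\qquad|b|^2=|Dv|^2-2D(X,X)+q^2 .
\]
With $S:=A^2-2X\otimes X$, formulas \eqref{eq-basic}--\eqref{eq-gauss} then give
\[
\dG Z_4\ge|D|^2-\tfrac25|Dv|^2+\tfrac45\ip DS+\tfrac9{10}q^2-|AX|^2+\tfrac25Vq+\tfrac25|\xi|^2-C\eps\cD .
\]
Let $S_0$ be the trace-free part of $S$. As $|Dv|^2\le\frac9{10}|D|^2$, the first three terms add up to at least $|\frac45D+\frac12S_0|^2-\frac14|S_0|^2$. Since $n\le10$,
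\[
|S_0|^2\le|S|^2-\tfrac1{10}(\tr S)^2=\tr A^4-\tfrac1{10}|A|^4-4|AX|^2+\tfrac{18}5q^2+\tfrac25q|A|^2 .
\]
Write the largest eigenvalue of $A^2$ as $t|A|^2$, with $t\le\frac9{10}$. Then
\[
\tr A^4\le\min\{t,\,t^2+(1-t)^2\}\,|A|^4\le0.82\,|A|^4 .
\]
The terms $q^2$ and $|AX|^2$ cancel, and we are left with
\begin{equation}\label{eq-Z4}
\dG Z_4\ge\big|\tfrac45D+\tfrac12S_0\big|^2+\tfrac25|\xi|^2+\tfrac25\rho q+0.3\,q|A|^2-0.18\,|A|^4-C\eps\cD .
\end{equation}

\emph{Step 2: Simons' identity.} We use it in divergence form, so that $R^h$ is not differentiated. Let
\[
W_i:=A_{jk}\nabla_jA_{ik}-A_{ij}\nabla_kA_{jk},\qquad\text{so that}\qquad W=\tfrac12\nabla|A|^2+O(\eps|A|).
\]
Let $\{e_i\}$ diagonalize $A$, with eigenvalues $\lambda_i$. Commuting derivatives,
\[
\dv W=\nabla_iA_{jk}\nabla_jA_{ik}-|\dv A|^2+\sum_{i<j}\Sect_g(e_i,e_j)(\lambda_i-\lambda_j)^2 .
\]
By the Gauss equation $\Sect_g(e_i,e_j)\ge\lambda_i\lambda_j$, and $\sum_{i<j}\lambda_i\lambda_j(\lambda_i-\lambda_j)^2=-|A|^4$ by minimality. Hence
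\[
\dG\big(W-\tfrac12|A|^2X\big)\ge|\nabla A|^2-|A|^4-C\eps\cD .
\]
As in \cite{SSY}, the fact that $T$ is symmetric and trace-free implies
\[
|T|^2\ge\sum_iT_{iii}^2+3\sum_{i\ne j}T_{ijj}^2\ge\Big(1+\frac2n\Big)\sum_{i,j}T_{ijj}^2 .
\]
Thus $\frac12\big|\nabla|A|^2\big|\le|A|\big(\sqrt{5/6}\,|\nabla A|+C\eps\big)$. Set
\[
Z_5:=W-\tfrac12|A|^2X-1.19\,|A|^2z .
\]
By \eqref{eq-basic}, $-\dG(|A|^2z)=|A|^2(V+|z|^2-\frac14q)-\ip z{\nabla|A|^2}$. Because $1.19<\frac65$, the form $r^2+1.19\,(s^2-2\sqrt{5/6}\,rs)$ is positive definite. Taking $r=|\nabla A|$ and $s=|A||z|$, we get, for some $c>0$,
\begin{equation}\label{eq-Z5}
\dG Z_5\ge c\big(|\nabla A|^2+|A|^2|z|^2\big)+0.19\,|A|^4-0.2975\,q|A|^2-C\eps\cD .
\end{equation}

\emph{Step 3: conclusion.} In the sum of \eqref{eq-Z4} and \eqref{eq-Z5}, the coefficients of $|A|^4$ and $q|A|^2$ are $\frac1{100}$ and $\frac1{400}$. Furthermore,
\[
\dG\big((q-1)z\big)\ge\tfrac14q^2+V+|z|^2-|\xi|^2-Vq-\tfrac14q .
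\]
So the field $Z:=Z_4+Z_5+\frac1{800}(q-1)z$ satisfies, for some $c',c''>0$,
\begin{align*}
\dG Z&\ge c'\Big(\big|\tfrac45D+\tfrac12S_0\big|^2+|\xi|^2+|\nabla A|^2+(1+|A|^2)|z|^2+\Phi^2\Big)-C\eps\cD\\
&\ge(c''-C\eps)\cD .
\end{align*}
In the last step we used $|S_0|\le C\Phi$ and $q|z|^2\le2|\xi|^2+2|B|^2$. We now fix $\eps$ so that $C\eps\le c''/2$. Each term of $Z$ is bounded by $C\sqrt{\Phi\cD}$, so \eqref{eq-tr1} holds on all of $\Omega$. Since $\Phi\le q+V$, Lemma \ref{l-G} gives \eqref{eq-tr2}. This contradicts Lemma \ref{l-cut}, so $M$ is compact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A stable hypersurface has index zero, so it is compact by Theorem \ref{t1} or Theorem \ref{t2}. We may then take $\varphi\equiv1$ in \eqref{eq-st}. This gives $\int_MV\le0$, which is impossible because $\rho>0$.
\end{proof}

\end{document}
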